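\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title[Approximating Brown measures of directed graphs]
{Approximating Brown measures of directed graphs with random edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of a matrix to which the adjacency matrix of a sparse directed Erd\H{o}s--R\'enyi graph has been added. The main result is that, for locally convergent directed graphs and every positive density of added edges, the eigenvalue distribution converges to the Brown measure of the local limit. This gives limiting spectral laws for directed block models, partially reciprocal random graphs and directed small worlds of constant average degree. We also show that $o(n)$ random entries equal to one can replace the Gaussian noise in \'Sniady's regularization theorem. For integer matrices, the characteristic polynomials grow at the Fuglede--Kadison rate at every algebraic number that is not an algebraic integer. The proofs rest on lower bounds for the determinants of principal submatrices.
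\end{abstract}
\maketitle

\section*{Introduction}

The eigenvalue distribution of a large undirected graph is determined by the local limit of the graph. For directed graphs this is false. A directed path and a directed cycle on $n$ vertices have the same local limit, but the eigenvalues of the first all vanish, while those of the second are the $n$th roots of unity. The local limit does single out a candidate, its Brown measure \cite{Br}. For sparse random directed graphs, the cavity method of statistical physics predicts that this candidate is correct \cite{RP}, \cite{MNR}. The obstacle to a proof is that one exponentially small singular value can change the answer, cf.\ \cite{BC}.

For an $n\times n$ matrix $M$, let $\mu_M$ be the empirical distribution of its eigenvalues and $\nu_{M,z}$ that of the singular values of $M-z$. We say that a sequence $M_n$ has \emph{limiting potential} $u$ if, for every $z\in\bbC$, the measures $\nu_{M_n,z}$ converge weakly to a probability measure $\nu_z$ (in probability, if $M_n$ is random), and
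\[
u(z)=\int\log s\,d\nu_z(s).
\]
This is the case for bounded sequences that converge in $*$-moments, and for the adjacency matrices of graphs that converge locally in the sense of \cite{AL}. In these examples $e^{u(z)}$ is the Fuglede--Kadison determinant of $a-z$, where $a$ is the limit operator, and $\frac1{2\pi}\Delta u$ is the Brown measure of $a$.

Throughout, $A_n$ is a deterministic $n\times n$ matrix whose Hilbert--Schmidt norm satisfies
\begin{equation}\label{e:HS}
\|A_n\|_2^2\le Kn
\end{equation}
for a fixed $K$. Let $X_n(c)$ have independent entries, equal to $1$ with probability $c/n$ and to $0$ otherwise. Adding it to an adjacency matrix adds about $cn$ random directed edges to the graph.

\begin{problem}\label{prob}
Suppose that $A_n+X_n(c)$ has limiting potential $u$. Does its eigenvalue distribution converge to $\frac1{2\pi}\Delta u$?
\end{problem}

Our main result answers this for all locally convergent graphs and all $c>0$.

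\begin{theorem}[Approximation theorem for Brown measures]\label{t:fixed}
Let $A_n$ be the adjacency matrices of a locally convergent sequence of directed multigraphs, and let $c_n\to c\in(0,\infty)$. Then $M_n=A_n+X_n(c_n)$ has a limiting potential $u^c$, and
\[
\mu_{M_n}\longrightarrow\frac1{2\pi}\Delta u^c\qquad\text{weakly in probability.}
\]
\end{theorem}

When the density of the new edges tends to zero, the matrices need not be sparse.

\begin{theorem}[Approximation theorem; vanishing density]\label{t:small}
Let $A_n$ be complex matrices with limiting potential $u$. There is a sequence $\epsilon_n\to0$ such that, whenever $\epsilon_n\le c_n\to0$, the eigenvalue distribution of $M_n=A_n+X_n(c_n)$ converges weakly in probability to $\frac1{2\pi}\Delta u$.
\end{theorem}

The sequence $\epsilon_n$ has to depend on $A_n$. Indeed, if $A_n$ is a direct sum of nilpotent Jordan blocks of size $s_n\to\infty$ and $c_ns_n\to0$, then most blocks are left untouched.

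For integer matrices we obtain convergence of the determinants at prescribed points.

\begin{theorem}[Refined approximation theorem; the integral case]\label{t:refined}
In either of the two theorems, suppose that $A_n$ has integer entries, and write $u$ for the limiting potential of $M_n$. If $z$ is algebraic but is not an algebraic integer, then $u(z)$ is finite and
\[
\frac1n\log|\det(M_n-z)|\longrightarrow u(z)\qquad\text{in probability.}
\]
\end{theorem}

Without the random edges this fails for the directed path at $z=1/2$. The approximation of determinants also fails in general for quotients of groups \cite{Ka}.

Theorem \ref{t:fixed} for $A_n=0$ is the theorem of Sah, Sahasrabudhe and Sawhney \cite{SSS}. It followed the work of Rudelson and Tikhomirov \cite{RT} on the case $c_n\to\infty$. Deterministic summands were treated by Tao and Vu \cite{TV} for dense noise, and by Wood \cite{Wo} when $c_n$ is a power of $n$. We know of no earlier result for general $A_n$ and bounded $c_n$. \'Sniady \cite{Sn} proved the analogue of Theorem \ref{t:small} for a small Gaussian perturbation of every entry; see also \cite{GWZ}. Sparse Gaussian perturbations with about $n\log^2n$ entries were studied in \cite{SSZ}. Our perturbation is discrete and has $o(n)$ nonzero entries, although it is not small in operator norm.

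The proofs concern the regularized determinants
\begin{equation}\label{e:L}
L_\tau(M,z)=\frac1{2n}\log\det\big((M-z)^*(M-z)+e^{-2\tau}\big).
\end{equation}
We have $u=\lim_{\tau}\lim_nL_\tau(M_n,z)$, and the task is to exchange the two limits. Mathai and Yates \cite{MY}, following L\"uck \cite{Lu} and Farber \cite{Fa}, justify such an exchange for the spectral density functions of Harper operators. They bound a determinant from below, using the fact that the norm of a nonzero algebraic integer has modulus at least one, and deduce that there are few small nonzero eigenvalues. We use this bound together with its counterpart on average over $z$, namely that a monic polynomial cannot be small everywhere, cf.\ \cite{CS}.

Applied to $M_n-z$ itself, these bounds show only that $O(n/\tau)$ singular values lie below $e^{-\tau}$. The directed path has this property too. Our main step is to apply the bounds to \emph{principal submatrices}. If the number of singular values below $e^{-\tau}$ is of order $n/\tau$, then the singular vectors cannot be concentrated on a small set of coordinates, since the corresponding principal minor would be too small. So they are spread over a positive fraction of the coordinates (Proposition \ref{p:deloc}), and a random edge has a definite chance of increasing the determinant by a large factor. The determinant is bounded above, so this cannot happen often.

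From \cite{SSS} we take the plan of revealing the randomness in small steps while following a product of singular values, and of finishing with rows of high degree. The auxiliary random diagonal matrices below are a version of the pinning method of \cite{ACGM}. The computation in Lemma \ref{l:cavity} is modelled on the Bethe free energy of the cavity method.

Section \ref{s:prelim} collects the basic estimates, and Section \ref{s:proofs} proves the theorems. The lower bounds for determinants are established in Section \ref{s:lower}. The last section applies the results to specific ensembles. The method needs independent directed edges, and does not cover graphs with prescribed degrees or non-backtracking matrices.

\section{Regularized determinants}\label{s:prelim}

Let $(x_i,y_i)$, $i\ge1$, be independent uniform pairs in $\{1,\dots,n\}^2$, and put
\[
M_t=A_n+\sum_{i\le t}e_{x_i}e_{y_i}^*.
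\]
Let $M(c)$ be $M_t$ at an independent Poisson time of mean $cn$. The entries of $M(c)-A_n$ are independent Poisson variables of mean $c/n$. With probability at least $e^{-c^2/2}$ they are all at most one, and on this event they are conditionally independent Bernoulli variables of mean $c/(n+c)$. It therefore suffices to prove the theorems with $M_n=M(c_n)$.

We always have $c=O(1)$ and $t=O(n)$. The expected number of coincidences among the pairs $(x_i,y_i)$ is then bounded. Hence, for $M=M_t$ or $M=M(c)$,
\begin{equation}\label{e:norm}
\bbE\|M\|_2^2\le Cn,\qquad \bbP(\|M\|_2^2>Cn)\le C/n.
\end{equation}

We treat all three theorems at once by taking $z$ at random, independently of everything else. Its law $\beta$ is one of the following:
\begin{itemize}
\item[(A)] normalized Lebesgue measure on a disc of integer radius about $0$;
\item[(B)] the point mass at an algebraic number that is not an algebraic integer.
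\end{itemize}
Case (B) is used only for matrices with integer entries. In both cases $Q=M-z$ is almost surely invertible. The symbols $\bbP$ and $\bbE$ include the average over $z$. Constants $C$ depend only on $K$, $\beta$ and the bounds on $c$ and $t/n$, unless stated otherwise. We write $\log^-s=\max(0,-\log s)$.

\begin{lemma}\label{l:det}
Let $B$ be an $s\times s$ matrix with $\|B\|_2^2\le\kappa s$, where $\kappa\ge2$. Then
\[
\big\|\log^-|\det(B-z)|\big\|_{L^2(\beta)}\le Cs\log\kappa.
\]
Moreover, the mean of $\log^-|\det(B-z)|$ over any square of side $r\le1/2$ is at most $Cs\log(1/r)$.
\end{lemma}

\begin{proof}
See Section \ref{s:lower}.
\end{proof}

Put $L_\infty=\frac1n\log|\det Q|$, and let $N_\tau=N_\tau(M,z)$ be the number of singular values of $Q$ that are at most $e^{-\tau}$. The function $L_\tau$ decreases in $\tau$. Treating each singular value separately gives
\begin{equation}\label{e:cap}
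L_{2\tau}-L_{4\tau}\le\frac{2\tau N_\tau}{n}+e^{-2\tau}.
\end{equation}
The next lemma is the form in which we need the estimate of L\"uck and Mathai--Yates.

\begin{lemma}\label{l:luck}
For $M=M_t$ or $M=M(c)$, the variables $L_\tau$, $L_\infty$ and $\tau N_\tau/n$ are bounded in $L^2(\bbP)$, uniformly in $n$ and $\tau\ge0$.
\end{lemma}

\begin{proof}
We have $L_\infty\le L_\tau\le L_0\le\frac12\log(1+\|Q\|_2^2/n)$ and $\tau N_\tau\le n(L_0-L_\infty)$. Now use Lemma \ref{l:det} and \eqref{e:norm}.
\end{proof}

Suppose that $M(c_n)$ has limiting potential $u$, and put $u_\tau(z)=\frac12\int\log(s^2+e^{-2\tau})\,d\nu_z(s)$. By \eqref{e:norm} and Lemma \ref{l:luck}, $L_\tau\to u_\tau$ in $L^1(\bbP)$ for each fixed $\tau$. By monotone convergence, $u\in L^1(\beta)$ and $u_\tau\to u$ in $L^1(\beta)$.

Write $\Pi_V$ for the orthogonal projection onto a subspace $V$. We shall use the following standard fact about a positive definite matrix $H$:
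\begin{equation}\label{e:inv}
\text{if }\langle Hv,v\rangle\le\alpha\|v\|^2\text{ on }V,\text{ then }H^{-1}\ge\alpha^{-1}\Pi_V.
\end{equation}

We next compute the effect of one edge. Let $D$ be positive definite and diagonal, let $H=Q^*Q+D$, and set
\[
q_y=(H^{-1})_{yy},\qquad g_{yx}=(H^{-1}Q^*)_{yx},\qquad
r_x=1-(QH^{-1}Q^*)_{xx}.
\]
By the Woodbury identity, $r_x=\big((1+QD^{-1}Q^*)^{-1}\big)_{xx}\in(0,1]$.

\begin{lemma}\label{l:edge}
Replacing $Q$ by $Q+e_xe_y^*$ multiplies $\det H$ by
\[
\rho=|1+g_{yx}|^2+r_xq_y.
\]
If $r_x^+$ is the value of $r_x$ after $e_ye_y^*$ has been added to $D$, then $r_x^+\ge r_x$ and
\[
\log^-\rho\le\log4+\log(1+H_{yy})+\log(r_x^+/r_x).
\]
\end{lemma}

\begin{proof}
With $a=Q^*e_x$, the matrix $H$ changes by $ae_y^*+e_ya^*+e_ye_y^*$. Omitting subscripts, the determinant lemma gives
\[
\rho=\det\left[1+\begin{pmatrix}0&1\\1&1\end{pmatrix}
\begin{pmatrix}1-r&\bar g\\ g&q\end{pmatrix}\right]=|1+g|^2+rq.
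\]
The Sherman--Morrison formula gives $r^+=r+|g|^2/(1+q)$. If $|g|\le1/2$, then $\rho\ge1/4$. Otherwise $r^+\ge1/(4(1+q))$, so that
\[
\rho\ge rq\ge\frac14\cdot\frac{q}{1+q}\cdot\frac r{r^+}.
\]
Finally, $q\ge1/H_{yy}$.
\end{proof}

We end this section by describing the limit in Theorem \ref{t:fixed}. Let $\bbG$ be the local limit of the graphs with adjacency matrices $A_n$. Starting from a copy of $\bbG$, give each vertex independent Poisson$(c)$ numbers of new outgoing and incoming edges. Join each new edge to the root of a fresh copy of $\bbG$, and repeat this at all vertices of the new copies. Call the resulting rooted graph $\bbG_c$. Exploring the neighbourhoods of two independent uniform vertices shows that the graph of $M(c_n)$ converges locally in probability to $\bbG_c$ when $c_n\to c$.

For a graph with adjacency operator $a$ and a fixed $z$, consider
\[
\cB=\begin{pmatrix}0&a-z\\ a^*-\bar z&0\end{pmatrix}.
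\]
It acts on two copies of the vertex set, which we call rows and columns. On a unimodular graph such as $\bbG_c$, it is almost surely essentially self-adjoint on finitely supported functions, cf.\ \cite{Bo}. Indeed, consider the functions supported at vertices whose degree, and whose neighbours' degrees, are at most $R$. On these $\cB$ is bounded and symmetric, so they meet the deficiency spaces trivially. Their normalized von Neumann dimension tends to one as $R\to\infty$, so the deficiency spaces vanish.

Since the underlying graph of $\cB$ is bipartite, the diagonal entries of $(\cB-i\eta)^{-1}$, $\eta>0$, have the form $ih_x$ at a row $x$ and $ih'_y$ at a column $y$, where $0<h_x,h'_y\le1/\eta$. For a finite matrix,
\begin{equation}\label{e:h}
h_x=\eta\big((QQ^*+\eta^2)^{-1}\big)_{xx},\qquad
h'_y=\eta\big((Q^*Q+\eta^2)^{-1}\big)_{yy}.
\end{equation}
Let $\sh$ and $\sh'$ be independent variables with the laws of these two numbers at the root of $\bbG_c$. Local convergence of essentially self-adjoint operators implies strong resolvent convergence \cite[Theorem VIII.25]{RS}. Hence $M(c_n)$ has a limiting potential $u^c$. Also, for each $z$ and $\eta$, the empirical distributions of the numbers \eqref{e:h} converge in probability to the laws of $\sh$ and $\sh'$.

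\section{Proofs of the approximation theorems}\label{s:proofs}

The following proposition is our main consequence of the lower bound for determinants.

\begin{proposition}\label{p:deloc}
Let $\|M\|_2^2\le Cn$. Let $\theta>0$ be smaller than a suitable constant, and let $\theta^{-3}\le\tau\le\theta n$. Then the following holds for all $z$ outside a set of $\beta$-measure $O(\theta)$. If $V\subset\bbC^n$ is a subspace with
\[
\dim V\ge\theta n/\tau,\qquad \|Qv\|\le e^{-\tau}\|v\|\quad(v\in V),
\]
then $\|\Pi_Ve_y\|^2\ge e^{-\tau/2}$ for at least $\theta^4n$ indices $y$.
\end{proposition}

\begin{proof}
See Section \ref{s:lower}.
\end{proof}

Call $(M,z)$ \emph{$(\theta,\tau)$-regular} if this conclusion holds for both $M$ and its transpose. It then applies to spaces of left singular vectors as well as right ones. By \eqref{e:norm}, for $M=M_t$ or $M=M(c)$,
\begin{equation}\label{e:reg}
\bbP\big((M,z)\text{ is not $(\theta,\tau)$-regular}\big)\le C\theta.
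\end{equation}

Put $\ell_\tau(t)=\bbE L_\tau(M_t,z)$. We first show that random edges cannot lower this quantity by much.

\begin{lemma}\label{l:loss}
If $\tau\ge1$, $1\le m=O(n)$ and $t\le t'\le t+m$, then
\[
\ell_\tau(t')\ge\ell_\tau(t)-C\,\frac{m+\tau\sqrt m}{n}.
\]
\end{lemma}

\begin{proof}
Let $w_1,w_2,\dots$ be independent uniform indices, which we call \emph{pins}, and put $P_b=\sum_{i\le b}e_{w_i}e_{w_i}^*$. Let $B=\lceil\sqrt m\,\rceil$ and choose $b$ uniformly from $\{0,\dots,B-1\}$. With $Q_t=M_t-z$, define
\[
\Psi(t)=\bbE\log\det(Q_t^*Q_t+P_b+e^{-2\tau}).
\]
A pin multiplies the determinant by a factor between $1$ and $1+e^{2\tau}$. Therefore
\begin{equation}\label{e:Psi}
2n\ell_\tau(t)\le\Psi(t)\le2n\ell_\tau(t)+3B\tau.
\end{equation}

Let $\rho_t$ be the factor of Lemma \ref{l:edge} for the next edge $(x,y)=(x_{t+1},y_{t+1})$, with $D=P_b+e^{-2\tau}$. Then $\Psi(t+1)-\Psi(t)=\bbE\log\rho_t$. By Jensen's inequality, $\bbE\log(1+H_{yy})\le C$.

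Write $r_x^{(b)}$ to show the number of pins. Since $y$ is distributed like a new pin, the average over $b$ telescopes:
\[
\bbE\log\frac{r_x^+}{r_x}=\frac1B\,\bbE\log\frac{r_x^{(B)}}{r_x^{(0)}}
\le\frac1B\,\bbE\log\big(1+e^{2\tau}(Q_tQ_t^*)_{xx}\big)\le\frac{C\tau}{B}.
\]
Thus
\begin{equation}\label{e:minus}
\bbE\log^-\rho_t\le C(1+\tau/B).
\end{equation}
Sum this over at most $m$ steps and use \eqref{e:Psi}.
\end{proof}

Many small singular values would, on the other hand, make the determinant increase.

\begin{lemma}\label{l:gain}
Suppose that $\kappa=\min(\tau,n/\tau)^{1/2}$ exceeds a suitable constant, and let $m=\lceil\kappa n/\tau\rceil$. Among any $m$ consecutive times there is a $t$ such that
\[
\bbE\big[\tau N_\tau(M_t,z)\big]\le C\kappa^{-1/18}n.
\]
\end{lemma}

\begin{proof}
Keep the notation of the last proof, and put $\theta=\kappa^{-1/9}$. Since $\kappa^2$ is at most $\tau$ and at most $n/\tau$, we have $\theta^{-3}\le\tau\le\theta n$, $B\le\theta n/\tau$ and
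\begin{equation}\label{e:m}
m+\tau\sqrt m\le C\kappa^{-1/2}n.
\end{equation}
By Lemma \ref{l:luck} and \eqref{e:Psi}, $|\Psi|\le Cn$. Together with \eqref{e:minus}, this gives
\begin{equation}\label{e:plus}
\sum_t\bbE\log^+\rho_t\le Cn,
\end{equation}
where the sum is over the $m$ given times.

Let $\mathcal E_t$ be the event that $(M_t,z)$ is $(\theta,\tau)$-regular and $N_\tau\ge2\theta n/\tau$. On this event, consider the right singular vectors with singular value at most $e^{-\tau}$. Let $V$ be the subspace of their span consisting of the vectors that vanish at the pins. Then $\dim V\ge\theta n/\tau$, and $H^{-1}\ge\frac12e^{2\tau}\Pi_V$ by \eqref{e:inv}. Hence $q_y\ge\frac12e^{3\tau/2}$ for at least $\theta^4n$ indices $y$.

If $V'$ is the span of the corresponding left singular vectors, then
\[
(1+Q_tD^{-1}Q_t^*)^{-1}\ge(1+e^{2\tau}Q_tQ_t^*)^{-1}\ge\tfrac12\Pi_{V'}.
\]
Hence $r_x\ge\frac12e^{-\tau/2}$ for at least $\theta^4n$ indices $x$. The ends of the new edge are independent, so $\rho_t\ge e^\tau/4$ with conditional probability at least $\theta^8$.

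By \eqref{e:plus}, some $t$ satisfies
\[
\bbP(\mathcal E_t)\le\frac{Cn}{m\tau\theta^8}\le\frac{C}{\kappa\theta^8}=C\theta.
\]
With \eqref{e:reg}, we get $\bbP(\tau N_\tau\ge2\theta n)\le C\theta$ at this time. Lemma \ref{l:luck} and the Cauchy--Schwarz inequality give $\bbE[\tau N_\tau]\le C\theta^{1/2}n$.
\end{proof}

Exponentially small singular values need a separate argument. We use the Kolmogorov--Rogozin inequality \cite{Ro}. Let $\mathcal Q(Y)$ be the largest probability that a real random variable $Y$ lies in an interval of a given length. For independent $Y_i$, the inequality states that $\mathcal Q(\sum Y_i)\le C(\sum(1-\mathcal Q(Y_i)))^{-1/2}$.

It follows that if $Y$ is a complex compound Poisson variable whose jumps of modulus at least $a$ have total rate $\lambda$, then
\begin{equation}\label{e:KR}
\bbP(|1+Y|\le a/5)\le C\lambda^{-1/2}.
\end{equation}
To see this, we may assume that $\lambda\ge2$ and that the jumps whose real part has modulus at least $a/2$ have rate at least $\lambda/2$. Condition on the other jumps, and split these into independent pieces of rate between $1$ and $2$. Each piece has no jump, and has exactly one jump, with probabilities bounded below.

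\begin{lemma}\label{l:last}
Suppose that $c_n\log n\to\infty$. For each $\theta>0$, the smallest singular value $\sigma$ of $M(c_n)-z$ satisfies $\bbP(\sigma\le e^{-2\theta n})\to0$.
\end{lemma}

\begin{proof}
Fix a small $\theta$ and a large integer $J$, and write $M=M(c_n)$. Choose $\Lambda$ uniformly from $\{2^{J+1},\dots,2^{2J}\}$, and choose a uniform row $x$. Let $M'$ be obtained from $M$ by adding independent Poisson$(\Lambda/n)$ variables to the entries of this row.

Given $\Lambda$, the law of $M'$ has density
\[
\frac1n\sum_{i=1}^ne^{-\Lambda}(1+\Lambda/c_n)^{d_i}
\]
with respect to that of $M$, where $d_i$ is the number of random edges in row $i$. The variance of this density is at most $e^{\Lambda^2/c_n}/n$, which tends to zero. So $\Phi=L_\infty(M,z)$ and $\Phi'=L_\infty(M',z)$ satisfy
\begin{equation}\label{e:tv}
\bbE[\arctan\Phi'-\arctan\Phi]\to0.
\end{equation}
Put $v=Q^{-1}e_x$. Then $\Phi'-\Phi=\frac1n\log|1+Y|$, where, given $M,z,x$ and $\Lambda$, the variable $Y$ is compound Poisson with a jump $v_y$ at rate $\Lambda/n$ for each $y$.

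We first bound the chance of a decrease. Let $p$ be the fraction of indices $y$ with $|v_y|\ge1/n$. With conditional probability at least $1-p\Lambda-o(1)$, there are at most $n/2$ jumps and all are smaller than $1/n$, so that $|1+Y|\ge1/2$. Combining this with \eqref{e:KR} and averaging over $\Lambda$, which is independent of $p$, we obtain
\[
\bbP\Big(|1+Y|\le\frac1{5n}\Big)\le\bbE\min\big(p\Lambda,\,C(p\Lambda)^{-1/2}\big)+o(1)\le\frac CJ+o(1).
\]

Next let $\mathcal E$ be the event that $(M,z)$ is $(\theta,\theta n)$-regular and $\sigma\le e^{-2\theta n}$. On $\mathcal E$, a unit left singular vector $w$ for $\sigma$ has $|w_x|\ge e^{-\theta n/4}$ for at least $\theta^4n$ indices $x$. For these, $\|v\|\ge|w_x|/\sigma\ge e^{7\theta n/4}$. As $\|Qv\|=1$, regularity also applies to the line spanned by $v$. Thus $|v_y|\ge e^{3\theta n/2}$ for at least $\theta^4n$ indices $y$. If $J$ is large in terms of $\theta$, then \eqref{e:KR} shows that $\Phi'\ge\Phi+\theta$ with conditional probability at least $\theta^4/2$.

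Inserting the two estimates in \eqref{e:tv} gives
\[
\limsup_n\ \bbE\big[(\arctan(\Phi+\theta)-\arctan\Phi)\,1_{\mathcal E}\big]\le\frac{C}{\theta^4J}.
\]
Here $J$ is arbitrarily large, and $\Phi$ is tight by Lemma \ref{l:luck}. Hence $\bbP(\mathcal E)\to0$. By \eqref{e:reg}, $\limsup_n\bbP(\sigma\le e^{-2\theta n})\le C\theta$. The left side increases as $\theta$ decreases, so it is zero for every $\theta$.
\end{proof}

We can now remove the regularization at the cost of a small fraction of the edges.

\begin{proposition}\label{p:chain}
Let $\gamma=\gamma_n\le c_n$ be smaller than a suitable constant, and suppose that $\gamma_n\log n\to\infty$. Then
\[
\bbE L_\infty(M(c_n),z)\ge\bbE L_{400/\gamma^2}(M(c_n-\gamma),z)-C\gamma^{1/18}-o(1).
\]
\end{proposition}

\begin{proof}
Couple the two matrices as $M_{t_0}$ and $M_{t_1}$, where $t_1-t_0$ is Poisson of mean $\gamma n$, and condition on these times. By Lemma \ref{l:luck}, we may discard the event of vanishing probability on which $t_1>Cn$ or $t_1-t_0\notin[\gamma n/2,2\gamma n]$.

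Fix a large $k$. Put $\tau_j=2^j\cdot200/\gamma^2$ for those $j\ge0$ with $\tau_j\le n/k$, and let $\kappa_j$ and $m_j$ be as in Lemma \ref{l:gain}. Then
\[
\sum_jm_j\le\sum_j2n\tau_j^{-1/2}\le\gamma n/2,\qquad
\sum_j\kappa_j^{-1/18}\le C(\gamma^{1/18}+k^{-1/36}).
\]
So there are consecutive time intervals of lengths $m_0,m_1,\dots$ in $[t_0,t_1]$, the last of which ends at $t_1$. By Lemma \ref{l:loss}, $\ell_{2\tau_0}$ decreases by at most $C\gamma+o(1)$ between $t_0$ and the start of the first interval.

In the $j$th interval, choose $t$ by Lemma \ref{l:gain}. Follow $\ell_{2\tau_j}$ up to time $t$. At that time pass to $\ell_{4\tau_j}=\ell_{2\tau_{j+1}}$, and follow it to the end of the interval. By Lemma \ref{l:loss}, \eqref{e:m} and \eqref{e:cap}, the total decrease in this interval is at most $C\kappa_j^{-1/18}$. The final parameter exceeds $n/k$, so
\[
\ell_{n/k}(t_1)\ge\ell_{2\tau_0}(t_0)-C(\gamma^{1/18}+k^{-1/36})-o(1).
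\]
Average over the times. If $\sigma\ge e^{-n/(2k)}$, then $L_{n/k}-L_\infty\le e^{-n/k}$. Lemmas \ref{l:last} and \ref{l:luck} therefore show that $\bbE(L_{n/k}-L_\infty)\to0$ for $M(c_n)$. Finally let $k\to\infty$.
\end{proof}

For Theorem \ref{t:fixed} we must also exclude a jump of $u^c$ as a function of $c$. The next lemma does so by exploiting the rows that receive two random edges.

\begin{lemma}\label{l:cavity}
In the setting of Theorem \ref{t:fixed}, for $c$ in a compact subset of $(0,\infty)$ and all large $\tau$,
\[
\int(u^c_\tau-u^c)\,d\beta\le C\tau^{-1/26},
\]
where $C$ also depends on the compact set.
\end{lemma}

\begin{proof}
Put $\eta=e^{-\tau}$. Fix a $z$ that is not an eigenvalue of any $A_n$, and write $\bfE$ for expectation at this $z$. Let $\sh'_1,\sh'_2$ be further independent copies of $\sh'$. We claim that
\begin{equation}\label{e:two}
\bfE\log\big(1+\sh\min(\sh'_1,\sh'_2)\big)\le C\big(1+\liminf_nR_n(z)\big),
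\end{equation}
where $R_n(z)=2(L_0-L_\infty)(A_n,z)\ge0$.

Give each vertex of the graph of $A_n$ independent Poisson$(c)$ numbers of outgoing and incoming edges, each joined to the root of its own copy of $\bbG_c$. Seen from a uniform original vertex, this graph converges locally to $\bbG_c$. Its operator $\cB$ is a finite rank perturbation of a direct sum of essentially self-adjoint operators. So the numbers $h_x$ and $h'_y$ of this graph, at a uniform original vertex, converge in law to $\sh$ and $\sh'$.

Eliminate the attached copies by a Schur complement. With $Q=A_n-z$, we get
\[
h_x=\big((P+QP'^{-1}Q^*)^{-1}\big)_{xx},\qquad
h'_y=\big((P'+Q^*P^{-1}Q)^{-1}\big)_{yy}.
\]
Here $P=\eta+W$ and $P'=\eta+W'$ are diagonal, with independent entries. The entry $W_x=\sum_iw_i$ is a sum of Poisson$(c)$ many independent copies of $\sh'$. The entry $W'_y$ is such a sum of copies of $\sh$. Let $k_x\ge h_x$ be the value of $h_x$ when $W_x$ is replaced by zero. It is independent of the weights $w_i$ in row $x$, and
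\[
h_x=k_x/s_x,\qquad s_x=1+\sum_ia_i,\qquad a_i=w_ik_x.
\]

By the Cauchy--Binet formula,
\[
e^{F}:=\det P'\,\det(P+QP'^{-1}Q^*)
=\sum_{|I|=|J|}\ \prod_{x\in I}P_x\prod_{y\in J}P'_y\ |\det Q_{I^cJ^c}|^2.
\]
Normalize the terms of this sum to a probability measure on pairs $(I,J)$. Logarithmic differentiation shows that $x\in I$ has probability $P_xh_x$, and that $y\in J$ has probability $P'_yh'_y$. Jensen's inequality then gives
\begin{equation}\label{e:upper}
F\le\log\det(1+Q^*Q)+\sum_xP_xh_x\log P_x+\sum_yP'_yh'_y\log P'_y.
\end{equation}
For a lower bound, put $S=\eta+QP'^{-1}Q^*$. Hadamard's inequality gives
\[
\frac{\det S}{\det(S+W)}=\det\big(1-W^{1/2}(S+W)^{-1}W^{1/2}\big)\le\prod_x(1-W_xh_x)=\prod_xs_x^{-1}.
\]
Since $\det P'\det S\ge|\det Q|^2$, it follows that
\begin{equation}\label{e:lowerF}
F\ge\log|\det Q|^2+\sum_x\log s_x.
\end{equation}

If row $x$ has $d$ weights, then the entropy of the probability vector $(\eta,w_1,\dots,w_d)/P_x$ is at most $\log(1+d)$. As $P_xh_x\le1$ and $\eta<1$, we obtain
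\[
P_xh_x\log P_x\le\log(1+d)+\sum_iw_ih_x\log w_i.
\]
Columns satisfy the same bound. Let $h_x^{(i)}$ be the value of $h_x$ with $w_i$ deleted. Then
\[
w_ih_x=\frac{w_ih_x^{(i)}}{1+w_ih_x^{(i)}}=\frac{a_i}{s_x},\qquad
1+w_ih_x^{(i)}=\frac{s_x}{s_x-a_i}.
\]
The Mecke formula for a Poisson process says that $\bfE\sum_i\phi(w_i,h_x^{(i)})=c\,\bfE\phi(\sh',h_x)$, with $\sh'$ independent of $h_x$. Apply it to rows and to columns, and take $x$ uniform. With $\xi=\sh\sh'$, the bounds \eqref{e:upper} and \eqref{e:lowerF} yield
\[
\bfE\log s_x\le R_n+C+c\,\bfE\Big[\frac{\xi}{1+\xi}\,(\log\sh'+\log\sh)\Big]+o(1).
\]
The passage to the limit is justified because the functions involved are bounded and continuous for fixed $\eta$. Now use $\log\xi\le\log(1+\xi)$, and apply the Mecke formula in reverse. This gives
\[
\bfE\Big[\log s_x-\sum_i\frac{a_i}{s_x}\log\frac{s_x}{s_x-a_i}\Big]\le R_n+C+o(1).
\]
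The bracket equals
\[
\frac1{s_x}\log s_x+\sum_i\frac{a_i}{s_x}\log(s_x-a_i),
\]
so it is nonnegative. When the row has exactly two weights, it is at least $\log(1+k_x\min(w_1,w_2))$. This event has probability $c^2e^{-c}/2$ and is independent of $k_x$. Since $k_x\ge h_x$, claim \eqref{e:two} follows.

Let $f(z)$ and $f'(z)$ be the probabilities that $\sh$ and $\sh'$, respectively, are at least $\frac12e^{\tau/2}$. By \eqref{e:two}, Fatou's lemma and Lemma \ref{l:luck}, $\int ff'^2\,d\beta\le C/\tau$. Put $\theta=\tau^{-1/13}$. Then the set where $\min(f,f')\ge\theta^4$ has $\beta$-measure at most $C\theta$.

We return to the matrix $M(c)$. Suppose that $(M(c),z)$ is $(\theta,\tau)$-regular and $\tau N_\tau\ge\theta n$. By \eqref{e:h}, at least $\theta^4n$ of the $h_x$, and at least $\theta^4n$ of the $h'_y$, are at least $\frac12e^{\tau/2}$. For a fixed $z$ with $\min(f,f')<\theta^4$, the probability of this tends to zero. Using \eqref{e:reg}, we conclude that
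\[
\limsup_n\bbP(\tau N_\tau\ge\theta n)\le C\theta.
\]
By Lemma \ref{l:luck} and \eqref{e:cap}, $\int(u^c_{2\tau}-u^c_{4\tau})\,d\beta\le C\theta^{1/2}$. Summing over dyadic multiples of $\tau$ proves the lemma.
\end{proof}

The three theorems of the introduction follow from the next one. Case (B) is Theorem \ref{t:refined}. In case (A), recall that $\mu_M=\frac1{2\pi}\Delta L_\infty(M,\cdot)$. Convergence in $L^1$ on every disc thus gives vague convergence of $\mu_M$ in probability. Tightness follows from $\int|\lambda|^2d\mu_M(\lambda)\le\|M\|_2^2/n$.

\begin{theorem}\label{t:L1}
In the setting of Theorem \ref{t:fixed} or Theorem \ref{t:small}, let $u$ be the limiting potential of $M(c_n)$. Then, for every $\beta$ of type (A) or (B),
\[
\bbE\,|L_\infty(M(c_n),z)-u(z)|\longrightarrow0.
\]
\end{theorem}

\begin{proof}
We have $L_\infty\le L_\tau$, $L_\tau\to u_\tau$ and $u_\tau\to u$, with both limits in $L^1$. So it is enough to show that
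\begin{equation}\label{e:goal}
\liminf_n\bbE L_\infty(M(c_n),z)\ge\int u\,d\beta.
\end{equation}
We use the fact that a perturbation of rank $r$ changes the distribution function of $\nu_{M,z}$ by at most $r/n$.

Consider first Theorem \ref{t:small}. As $c_n\to0$, the matrices $M(c_n)$ and $A_n$ have the same limiting potential. There are countably many measures $\beta$. By a diagonal argument, we can choose $\epsilon_n\to0$ so slowly that $\epsilon_n\log n\to\infty$ and
\[
\liminf_n\int L_{400/\epsilon_n^2}(A_n,z)\,d\beta\ge\int u\,d\beta
\]
for all of them. Proposition \ref{p:chain} with $\gamma_n=c_n\ge\epsilon_n$ gives \eqref{e:goal}.

Now consider Theorem \ref{t:fixed}. For fixed small $\gamma>0$ and fixed large $\tau$, Proposition \ref{p:chain} and Lemma \ref{l:cavity} give
\[
\liminf_n\bbE L_\infty\ge\int u^{c-\gamma}\,d\beta-C\gamma^{1/18}
\ge\int u_\tau^{c-\gamma}\,d\beta-C\tau^{-1/26}-C\gamma^{1/18}.
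\]
By the rank inequality and the bound on second moments, $u_\tau^{c-\gamma}\to u^c_\tau$ in $L^1(\beta)$ as $\gamma\to0$. Let $\gamma\to0$ and then $\tau\to\infty$.
\end{proof}

\section{Lower bounds for determinants of principal submatrices}\label{s:lower}

\begin{proof}[Proof of Lemma \ref{l:det}]
If $\lambda_1,\dots,\lambda_s$ are the eigenvalues of $B$, then
\[
\log^-|\det(B-z)|\le\sum_i\log^-|z-\lambda_i|.
\]
This proves the estimate in case (A) and the estimate on squares.

In case (B) we follow \cite{Fa} and \cite{MY}. The eigenvalues of $B$ are algebraic integers, so $\det(B-z)\ne0$. Choose a positive integer $a$ such that $az$ is an algebraic integer. Then $a^s\det(B-z)$ is a nonzero algebraic integer of $\bbQ(z)$, and its norm has modulus at least one. For each conjugate $z'$ of $z$,
\[
|a^s\det(B-z')|\le a^s\big(\|B-z'\|_2^2/s\big)^{s/2}\le(C\kappa)^{s/2}.
\]
Dividing the norm by the factors with $z'\ne z$ gives $|\det(B-z)|\ge(C\kappa)^{-Cs}$.
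\end{proof}

For the rest of the section, let $M$, $\theta$ and $\tau$ be as in Proposition \ref{p:deloc}, and put $d=\theta n/\tau$. Then $d\ge1$ and $n/d\le\tau^2$. Since $\theta$ is small, $\tau$ is large, and powers of $\tau$ are negligible compared with exponentials of $\tau$. We write $v_S$ for the vector that agrees with $v$ on $S$ and vanishes elsewhere.

\begin{lemma}\label{l:minor}
Let $|S|\le\theta^2n$. Suppose that there is a subspace of dimension at least $d/4$ on which
\[
\|Qv\|\le e^{-\tau}\|v\|\qquad\text{and}\qquad\|v_{S^c}\|^2\le e^{-\tau/6}\|v\|^2.
\]
Then $\log|\det Q_{SS}|\le-\theta n/200$.
\end{lemma}

\begin{proof}
Fewer than $d/8$ singular values of $Q$ exceed $(8\|Q\|_2^2/d)^{1/2}$, and this number is at most $C\tau$. Restrict to the vectors $v$ for which $v_{S^c}$ is orthogonal to the corresponding right singular vectors. They form a space of dimension greater than $d/8$, on which
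\[
\|Q_{SS}v_S\|\le\|Qv\|+\|Qv_{S^c}\|\le(e^{-\tau}+C\tau e^{-\tau/12})\|v\|\le e^{-\tau/13}\|v_S\|.
\]
So $Q_{SS}$ has more than $d/8$ singular values that are at most $e^{-\tau/13}$. The product of the others is at most
\[
\det(1+Q_{SS}^*Q_{SS})^{1/2}\le(1+Cn/|S|)^{|S|/2}.
\]
Hence $\log|\det Q_{SS}|\le-\theta n/104+C\theta^2\log(1/\theta)\,n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:deloc}]
Let $Z$ be the set of $z$ in the support of $\beta$ at which the conclusion fails; it is semialgebraic. For $z\in Z$, choose a subspace $V$ that violates the conclusion, and put
\[
S(z)=\{y:\|\Pi_Ve_y\|^2\ge e^{-\tau/2}\},\qquad\text{so that }|S(z)|<\theta^4n.
\]

\emph{Case (B).} The quadratic form $\|v_{S(z)^c}\|^2$ on $V$ has trace at most $ne^{-\tau/2}$. So it is at most $(2n/d)e^{-\tau/2}\|v\|^2$ on a subspace of dimension at least $d/2$. Lemma \ref{l:minor} applies with $S=S(z)$. But Lemma \ref{l:det} gives $\log|\det Q_{SS}|\ge-C\theta^4\log(1/\theta)\,n$, a contradiction. Thus $Z$ is empty.

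\emph{Case (A).} Lemma \ref{l:det} is now an averaged estimate, and cannot be applied to a set that varies with $z$. We use random pins and subharmonicity to replace $S(z)$ by a set that is constant on small squares.

Take $b=\lfloor d/(8\theta^4)\rfloor$ independent uniform pins, and note that $b\le n$ and $b\tau\ge n/(16\theta^3)$. With $P_b$ as in Lemma \ref{l:loss}, put
\[
H=Q^*Q+P_b,\qquad F(z)=\log\det H,\qquad\phi_y(z)=\log\big(1+(H^{-1})_{yy}\big).
\]
We ignore the finitely many eigenvalues of $M$. In this proof $\bfE$ denotes expectation over the pins.

The number $\bfE\frac1n\sum_y\phi_y$ is the expected increase of $F$ caused by one more pin. These increments decrease with the number of pins. So this number is at most $b^{-1}(\bfE F-\log|\det Q|^2)$. By Lemma \ref{l:det}, its integral over a disc slightly larger than the support of $\beta$ is at most $Cn/b$.

Cover the support of $\beta$ by a grid of squares of side $\theta$. For a square $\square$, let $\square^*$ be the concentric disc of radius $2\theta$. Let $S_\square$ be the set of $y$ such that the mean of $\phi_y$ over $\square^*$ exceeds $\tau/100$. The discs $\square^*$ have bounded overlap, so Markov's inequality gives
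\begin{equation}\label{e:Sbox}
\bfE\sum_\square\theta^2|S_\square|\le\frac{Cn^2}{b\tau}\le C\theta^3n.
\end{equation}
Write $\overline F(z)$ for the mean of $F$ over the disc of radius $\theta$ about $z$. Call $z\in\square$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item[(i)] $|S_\square|>\theta^2n$;
\item[(ii)] $\log|\det Q_{S_\square S_\square}|\le-\theta n/200$;
\item[(iii)] $\overline F(z)-F(z)\ge\theta n/50$.
\end{itemize}

By \eqref{e:Sbox}, the expected area of the set (i) is at most $C\theta$. By \eqref{e:Sbox} and the estimate on squares in Lemma \ref{l:det}, that of the set (ii) is at most $C\theta^2\log(1/\theta)$. By the Cauchy--Binet formula, $e^F$ is a sum of squared moduli of polynomials in $z$. Thus $F$ is subharmonic, and its Riesz mass is $2n$ because $F=2n\log|z|+O(1)$ at infinity. Hence $\int_\bbC(\overline F-F)\le C\theta^2n$, and the set (iii) has area at most $C\theta$.

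By Fubini's theorem, it remains to show that each $z\in Z$ is exceptional with probability at least $1/2$. Fix such a $z$, its square $\square$ and its subspace $V$. With probability at least $1/2$, at most $d/4$ pins lie in $S(z)$. We show that $z$ is then exceptional.

Restrict to the vectors of $V$ that vanish at these pins. On this space the form $\langle P_bv,v\rangle$ has trace at most $be^{-\tau/2}$. So fewer than $d/4$ of its eigenvalues exceed $\theta^{-4}e^{-\tau/2}$. We obtain a subspace $V_1\subset V$ with $\dim V_1\ge d/2$ on which $\langle Hv,v\rangle\le e^{-\tau/3}\|v\|^2$. By \eqref{e:inv},
\[
H^{-1}\ge e^{\tau/3}\Pi_{V_1}.
\]

Consider the form $\|v_{S_\square^c}\|^2$ on $V_1$. If fewer than $d/4$ of its eigenvalues exceed $e^{-\tau/6}$, then (i) or (ii) holds by Lemma \ref{l:minor}.

Otherwise put $j=\lceil d/4\rceil$. The sum of the principal $j\times j$ minors of $\Pi_{V_1}$ indexed by subsets of $S_\square^c$ is the $j$th elementary symmetric function of these eigenvalues. So it is at least $e^{-j\tau/6}$. The number of such minors is at most $(en/j)^j\le e^{j\tau/24}$. Therefore some $J\subset S_\square^c$ with $|J|=j$ satisfies
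\[
\det(H^{-1})_{JJ}\ge e^{j\tau/8}.
\]
Keep this $J$ fixed, and define
\[
F_J=\log\det\Big(H+\sum_{y\in J}e_ye_y^*\Big)=F+\log\det\big(1+(H^{-1})_{JJ}\big).
\]
This function is also subharmonic, and $F_J\le F+\sum_{y\in J}\phi_y$ by Hadamard's inequality. The disc of radius $\theta$ about $z$ lies in $\square^*$ and has a quarter of its area. So each $\phi_y$ with $y\in J$ has mean at most $\tau/25$ over it. It follows that
\[
F(z)+\frac{j\tau}8\le F_J(z)\le\overline{F_J}(z)\le\overline F(z)+\frac{j\tau}{25}.
\]
As $j\tau\ge\theta n/4$, condition (iii) holds.
\end{proof}

\section{Sparse ensembles and their determinants}

Theorem \ref{t:L1} extends to random graphs $A_n$ that are independent of the added edges, provided that they converge locally in probability and satisfy \eqref{e:HS} with probability tending to one. To see this, pass to a subsequence along which these properties hold almost surely, and condition on the $A_n$.

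\begin{corollary}[Limiting spectral laws]\label{c:models}
For each of the following random directed graphs, the eigenvalue distribution converges weakly in probability to the Brown measure of the local limit.
\begin{enumerate}
\item Partially reciprocal graphs. Independently for each pair of vertices, both directed edges are present with probability $a/n$, and each of the two is present alone with probability $c/n$. Here $a\ge0$ and $c>0$.
\item Directed block models. The vertices lie in finitely many classes whose proportions converge. Each edge from class $i$ to class $j$ is present independently with probability $\kappa_{ij}/n$, where all $\kappa_{ij}>0$.
\item Directed small worlds. The vertices form a large cube or torus of $\bbZ^d$, with the edges $x\to x+v$ for $v$ in a fixed finite set. To these are added the edges of $X_n(c)$, where $c>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
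Part (3) is a case of Theorem \ref{t:fixed}. For (1) and (2), replace the Bernoulli variables by independent Poisson variables. Up to factors $1+O(1/n)$ in the rates, the original model is the Poisson model conditioned to have no repeated edges and, in (1), no loops and at most one single or double edge per pair. These events have probability bounded below.

The Poisson model has the form $M(c_n)$ with $c_n$ tending to a positive limit. In (1), $A_n$ consists of the double edges. In (2), fix $0<c<\min\kappa_{ij}$ and let $A_n$ have the rates reduced by $c$. In both cases $A_n$ converges locally in probability to a Galton--Watson tree, with several types in (2). So Theorem \ref{t:L1} applies.
\end{proof}

\begin{corollary}[Continuity in the density]
In Theorem \ref{t:fixed}, the Brown measure of $\bbG_c$ is a weakly continuous function of $c\in[0,\infty)$.
\end{corollary}

\begin{proof}
Take $\beta$ of type (A). For fixed $\tau$, the map $c\mapsto u_\tau^c\in L^1(\beta)$ is continuous. Lemma \ref{l:cavity} therefore gives continuity of $u^c$ for $c>0$. Letting $n\to\infty$ and then $\tau\to\infty$ in Lemma \ref{l:loss} gives $\int u^c\,d\beta\ge\int u^0\,d\beta-Cc$. Together with $u^c\le u^c_\tau$, this gives continuity at $c=0$. Now take Laplacians.
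\end{proof}

Finally, the refined theorem determines the exponential growth rate of certain finite abelian groups.

\begin{corollary}[Growth of cokernels]
Let $M_n$ and $u$ be as in Theorem \ref{t:refined}, and let $p,q$ be coprime integers with $q\ge2$. Then $\bbZ^n/(qM_n-p)\bbZ^n$ is finite, and
\[
\frac1n\log\big|\bbZ^n/(qM_n-p)\bbZ^n\big|\longrightarrow\log q+u(p/q)\qquad\text{in probability.}
\]
\end{corollary}

\begin{proof}
The order of the group is $q^n|\det(M_n-p/q)|$, and $p/q$ is not an algebraic integer.
\end{proof}

\end{document}
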